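\documentclass[11pt]{amsart}
\usepackage[marginratio=1:1,height=665pt,width=480pt,tmargin=70pt]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem \ref{thm:char}}
\newtheorem*{thmB}{Theorem \ref{thm:main}}
\newtheorem*{corC}{Corollary \ref{cor:domination}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\scC}{\mathcal{C}}
\newcommand{\scD}{\mathcal{D}}
\newcommand{\PGL}{\mathrm{PGL}(3,\RR)}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
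\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Flat para-CR structures on closed hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A para-CR 3-manifold is flat exactly when its Lewy curves are chains. We prove that flat para-CR structures, also called flag structures or flat path structures, exist on closed hyperbolic 3-manifolds. The examples are quotients of open subsets of the flag manifold of $\RR^3$. They have bounded volume and represent infinitely many commensurability classes. They come from a characterization, by explicit sign conditions, of the finite families of opposite flags for which the complement of the Legendrian leaves through the flags is hyperbolic with totally geodesic boundary. Incompressible tori are ruled out by means of the fibration formed by the Lewy curves through a point.
\end{abstract}

\subjclass{Primary: 57M50, 53C15; Secondary: 57K32, 22E40, 53A40, 32V99}
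\keywords{para-CR geometry, flag structure, Lewy curves, path geometry, hyperbolic 3-manifold, Schottky group}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

A local test for the flatness of a geometric structure raises a global question: which closed manifolds carry a structure that passes the test? In dimension three the decisive case is that of hyperbolic manifolds. They carry flat conformal and flat projective structures, because hyperbolic space is an open orbit of $\mathrm{SO}(3,1)$ in the corresponding models. This mechanism is not available in CR or para-CR geometry. In the CR case a closed hyperbolic example was nevertheless found by Schwartz \cite{Schwartz}. The present article deals with the para-CR case.

Extending a theorem of Faran \cite{Faran}, Kry\'nski and Makhmali \cite{KM} showed that a para-CR 3-manifold is flat if and only if its Lewy curves are chains. Flat para-CR structures have been studied globally under the name of \emph{flag structures}. Barbot \cite{Barbot01,Barbot10} constructed large families of them on Seifert manifolds and raised the existence problem for hyperbolic manifolds. Falbel and Thebaldi \cite{FT} gave an example on a cusped hyperbolic manifold. Further closed examples come from Anosov and Schottky groups \cite{GW,KLP,MM} and from the surgery of Falbel and Mion-Mouton \cite{FMM}. To our knowledge, no closed example has been shown to be hyperbolic.

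This paper has three goals. The first is to decide when the standard fundamental domain of a para-CR Schottky group is hyperbolic with totally geodesic boundary. The second is to produce closed hyperbolic flat para-CR manifolds from such domains. The third is to show that they fall into infinitely many commensurability classes. The outcome has no counterpart for classical Schottky groups in conformal or CR geometry, whose quotients are connected sums of copies of $S^1\times S^2$.

\subsection{Bouquets and Lewy curves: a first look}\label{sec:first}
The flat model of para-CR geometry in dimension three is the manifold
\[
\FF=\{(p,\ell)\in\RR\PP^2\times(\RR\PP^2)^*\ |\ p\in\ell\}
\]
of flags in the projective plane. The two Legendrian leaves through a flag $f=(p,\ell)$ are the circle $\alpha_p$ of flags with point $p$ and the circle $\beta_\ell$ of flags with line $\ell$. Their union $B_f$ is the \emph{bouquet} of $f$. A non-incident pair $(\hat p,\hat\ell)$ determines the \emph{Lewy curve}
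\[
\gamma_{\hat p\hat\ell}=\{(p,\ell)\in\FF\ |\ p\in\hat\ell,\ \hat p\in\ell\}.
\]

A bouquet has arbitrarily small neighborhoods that are exchanged with their complements by projective involutions. These neighborhoods are handlebodies of genus two, and they play the role that round balls play in conformal geometry. If one removes $k$ disjoint handlebodies of this kind from $\FF$, one obtains a compact manifold $P$. Two copies of $P$, glued by the involutions, form a closed flat para-CR manifold. This is a version of the constructions in \cite{MM,FMM}.

What is new here is the analysis of the topology of $P$. Unlike balls, bouquets are linked with each other. If the flags are $(p_i,\ell_i)$, the linking is recorded by the signs
\begin{equation}\label{eq:signs}
\ve_{ij}=\sgn \ell_i(p_j),
\end{equation}
where points and lines are represented by vectors and covectors. One has $\ve_{ii}=0$. The bouquets are disjoint exactly when $\ve_{ij}\neq0$ for all $i\ne j$, and the flags are then called pairwise \emph{opposite}. We show that these signs decide whether $P$ contains an essential annulus. We also show, using Lewy curves, that $P$ never contains an incompressible torus.

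\subsection{Outline of the article and main results}
In \S\ref{sec:prelim} we describe the handlebodies and involutions mentioned above and list the facts from 3-manifold topology that are needed. In \S\ref{sec:char} we study spheres, tori and annuli in $P$ and arrive at the following characterization.

\begin{thmA}
Let $(p_i,\ell_i)$ be a family of $k\geq2$ pairwise opposite flags. Then $P$ admits a hyperbolic metric with totally geodesic boundary if and only if, for all $i\neq j$, the signs
\[
\sigma_\mu=\ve_{i\mu}\ve_{j\mu},\qquad \tau_\nu=\ve_{\nu i}\ve_{\nu j}\ve_{ij}\ve_{ji},\qquad \mu,\nu\notin\{i,j\},
\]
have the following properties:
\begin{itemize}
\item[(a)] $\sigma_\mu$ takes both values $\pm1$.
\item[(b)] $\tau_\nu$ takes both values $\pm1$.
\item[(c)] There are $\mu,\nu$, possibly equal, with $\sigma_\mu=\tau_\nu$ and $\ve_{\nu\mu}\neq\ve_{\nu i}\ve_{ji}\ve_{j\mu}$.
\end{itemize}
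\end{thmA}

These conditions fail for flags tangent to a conic, but they hold for suitable flags placed at the vertices of a regular polygon. In \S\ref{sec:closed} this leads to our main result.

\begin{thmB}
For every odd $k\geq5$ there is a subgroup $\Gamma_k\cong\ZZ_k*\ZZ_k$ of $\PGL$ acting freely and properly discontinuously on an open set $\Omega_k\subset\FF$, such that $N_k=\Omega_k/\Gamma_k$ is a closed hyperbolic 3-manifold. The induced para-CR structure on $N_k$ is flat and its contact structure is tight. The manifolds $N_k$ have bounded volume and represent infinitely many commensurability classes.
\end{thmB}

Flatness passes to finite covers, so the class of closed flat para-CR manifolds is topologically very large.

\begin{corC}
Every closed connected oriented 3-manifold is the target of a degree one map from a closed hyperbolic 3-manifold with a flat para-CR structure. There are flat para-CR structures on mapping tori of pseudo-Anosov diffeomorphisms of closed surfaces.
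\end{corC}

\subsection{Conventions}
We write $(x_1,x_2,x_3)$ for the coordinates of a point $p$ in a basis $e_1,e_2,e_3$ of $\RR^3$, and $(y_1,y_2,y_3)$ for those of a line $\ell$ in the dual basis $e_1^*,e_2^*,e_3^*$. Incidence means $\sum x_iy_i=0$. A point or a line and a chosen representative are denoted by the same letter. A manifold is called hyperbolic if it admits a metric of constant curvature $-1$. No compatibility between this metric and the para-CR structure is implied. Compact surfaces in 3-manifolds are two-sided and properly embedded. We write $\ZZ_k=\ZZ/k\ZZ$.

\section{Preliminaries on flat para-CR 3-manifolds}\label{sec:prelim}

This section sets up the Schottky construction in $\FF$. The material is essentially known, see \cite{MM,FMM}. We include proofs because we need the explicit form of the construction.

\subsection{The flat model and its double fibration}
A para-CR structure on a 3-manifold is a contact distribution with a splitting $\scC=\scD_1\oplus\scD_2$ into line fields. On $\FF$ these are the tangent fields to the circles $\beta_\ell$ and $\alpha_p$, which are the fibers of the double fibration $(\RR\PP^2)^*\leftarrow\FF\rightarrow\RR\PP^2$. A para-CR structure is \emph{flat} if it is locally equivalent to this one.

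The connected group $\PGL$ preserves the structure of $\FF$. Its subgroup $\mathrm{SO}(3)$ is transitive with stabilizer $\ZZ_2\times\ZZ_2$. Hence $\FF=S^3/Q_8$, where $Q_8$ is the quaternion group. The contact structure lifts to a left-invariant one on $S^3$, which is the standard contact structure.

Given two opposite flags $(p,\ell)$ and $(p',\ell')$, take $e_1=p$, $e_2=\ell\cap\ell'$ and $e_3=p'$. In such an \emph{adapted basis} the flags are
\[
f_+=(e_1,e_3^*),\qquad f_-=(e_3,e_1^*).
\]
Their bouquets will be denoted by $B_+$ and $B_-$.

\subsection{Tubes and inversions}
Let $\delta_t=\mathrm{diag}(e^t,1,e^{-t})$ and let $w$ be the involution exchanging $x_1$ and $x_3$. Define
\[
u=\frac{x_1^2-x_3^2}{|x|^2}+\frac{y_3^2-y_1^2}{|y|^2}\colon\FF\to\RR,\qquad \Sigma=\{u=0\},\qquad H=\{u\geq0\}.
\]
One has $u\circ w=-u$, $w\delta_tw=\delta_{-t}$ and $wB_\pm=B_\mp$. Write $\alpha^\pm$ for the circle $\alpha_p$ with $p=(1,0,\pm1)$, and $\beta^\pm$ for the circle $\beta_\ell$ with $\ell=(1,0,\pm1)$.

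\begin{proposition}\label{prop:model}
With the notation above, the following hold.
\begin{itemize}
\item[(a)] $H$ and $wH$ are handlebodies of genus two with common boundary $\Sigma$ and union $\FF$.
\item[(b)] The map $(t,q)\mapsto\delta_tq$ is a diffeomorphism $\RR\times\Sigma\to\FF\setminus(B_+\cup B_-)$. It takes $[0,\infty)\times\Sigma$ to $H\setminus B_+$, and $\bigcap_t\delta_tH=B_+$.
\item[(c)] The circles $\alpha^\pm,\beta^\pm$ lie in $\Sigma$ and form a basis of $H_1(\Sigma;\ZZ_2)$. Their only nonzero intersection numbers are $\alpha^+\cdot\beta^-=\alpha^-\cdot\beta^+=1$.
\item[(d)] If $x_1x_3\ne0$ has sign $\sigma$, then $\alpha_p$ is homotopic to $\alpha^\sigma$ in $\FF\setminus(B_+\cup B_-)$. If $y_1y_3\neq0$ has sign $\tau$, then $\beta_\ell$ is homotopic there to $\beta^\tau$.
\end{itemize}
\end{proposition}

\begin{proof}
For $q=(x,y)$ one has
\[
u(\delta_tq)=\tfrac12\tfrac{\mathrm d}{\mathrm dt}\log\Big((e^{2t}x_1^2+x_2^2+e^{-2t}x_3^2)(e^{-2t}y_1^2+y_2^2+e^{2t}y_3^2)\Big).
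\]
The logarithm of a sum of at least two distinct exponentials has positive second derivative. So $u$ has positive derivative along the flow $\delta_t$, except at the six flags $(e_i,e_j^*)$.

Near such a flag, let $l$ be the third index and use the coordinates $x=e_i+ae_l+ce_j$ and $y=e_j^*+be_l^*-(c+ab)e_i^*$. With $(\lambda_1,\lambda_2,\lambda_3)=(1,0,-1)$ one finds
\[
u=\lambda_i-\lambda_j+(\lambda_l-\lambda_i)a^2+(\lambda_j-\lambda_l)b^2+2(\lambda_j-\lambda_i)c^2+\cdots,
\]
where the dots are terms of order at least three. Thus $u$ is a Morse function and $0$ is a regular value. The critical points in $H$ are the maximum $f_+$ and the two points $(e_1,e_2^*)$ and $(e_2,e_3^*)$ of index two. This proves (a).

On $B_-$ one has $u\leq-1$. Suppose $q\notin B_-$, so that $(x_1,x_2)\ne0$ and $(y_2,y_3)\neq0$. As $t\to+\infty$, the first term of $u(\delta_tq)$ tends to $1$ if $x_1\neq0$ and to $0$ otherwise. The second term tends to $1$ if $y_3\ne0$ and to $0$ otherwise. If $x_1=y_3=0$, then $x_2y_2\neq0$, contrary to incidence. Hence $u(\delta_tq)>0$ for large $t$. Applying $w$ gives $u\geq1$ on $B_+$, and $u(\delta_{-t}q)<0$ for large $t$ when $q\notin B_+$. Therefore every orbit outside $B_+\cup B_-$ crosses $\Sigma$ exactly once, and transversely. This gives (b).

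Both terms of $u$ vanish on $\alpha^\pm$ and $\beta^\pm$. The circles $\alpha^\pm$ and $\beta^\mp$ meet in one point, where their tangents are distinct, and the other pairs are disjoint. This gives (c).

Finally, $\alpha_p$ avoids $B_+\cup B_-$ when $x_1x_3\neq0$, and each of the sets $\{\pm x_1x_3>0\}\subset\RR\PP^2$ is connected. The same holds for lines, which proves (d).
\end{proof}

\begin{definition}
A \emph{tube} about a flag $f$ is a set $gH$, where $g\in\PGL$ and $gf_+=f$. The associated \emph{inversion} is $gwg^{-1}$.
\end{definition}

Replacing $g$ with $g\delta_T$ for large $T$ shrinks the tube into any given neighborhood of $B_f$.

From now on $f_i=(p_i,\ell_i)$ is a family of $k\geq2$ pairwise opposite flags with bouquets $B_i$. We choose pairwise disjoint tubes $H_i$ about them, with inversions $w_i$, and set
\[
P=\FF\setminus\bigcup_i\Int H_i,\qquad P_{ij}=\FF\setminus\Int(H_i\cup H_j),\qquad \FF^\circ=\FF\setminus\bigcup_iB_i.
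\]
The manifold $\FF^\circ$ is obtained from $P$ by attaching the collars $H_i\setminus B_i\cong[0,\infty)\times\Sigma$.

\begin{corollary}\label{cor:basic}
No tube is contained in a ball or a solid torus in $\FF$. For $i\ne j$ one has $P_{ij}\cong[0,1]\times\Sigma$.
\end{corollary}

\begin{proof}
A tube is one half of a Heegaard splitting, so its fundamental group maps onto the non-cyclic group $\pi_1(\FF)=Q_8$. This gives the first claim.

The interior of $P_{ij}$ is homeomorphic to $\FF\setminus(B_i\cup B_j)\cong\RR\times\Sigma$. Thus $P_{ij}$ is compact, orientable and irreducible, and its fundamental group is that of $\Sigma$. Such a manifold is an interval bundle \cite[Chapter 10]{Hempel}. It has two boundary components, so it is a product.
\end{proof}

\subsection{Groups generated by inversions}

\begin{proposition}\label{prop:schottky}
The inversions $w_i$ generate a free product $\Gamma^*$ of $k$ copies of $\ZZ_2$, which acts properly discontinuously on the open set $\Omega=\bigcup_{g\in\Gamma^*}gP$. The subgroup $\Gamma$ of words of even length acts freely. The quotient $\Omega/\Gamma$ is a closed orientable flat para-CR manifold, and it consists of two copies of $P$ glued along each $\partial H_i$ by $w_i$.
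\end{proposition}

\begin{proof}
One has $w_i(\FF\setminus H_i)=\Int H_i$. Hence $w_iP\cap P=\partial H_i$, and $P\cup\bigcup_iw_iP$ is a neighborhood of $P$. By induction, a reduced word $w_{i_1}\cdots w_{i_n}$ with $n\geq2$ maps $P$ into $\Int H_{i_1}$.

So $\Gamma^*$ is a free product, and the translates of $P$ form a locally finite tiling of the open set $\Omega$. Two distinct tiles $gP$ and $g'P$ meet only if $g^{-1}g'$ is one of the $w_i$. The assertions follow.
\end{proof}

\subsection{Results from 3-manifold topology}
We shall use the following two theorems.

\begin{theorem}[Waldhausen {\cite[\S3]{Waldhausen}}]\label{thm:waldhausen}
An incompressible annulus in $[0,1]\times\Sigma$ that meets both boundary components is isotopic to $[0,1]\times c$ for an essential simple closed curve $c$. Any other incompressible annulus is boundary parallel.
\end{theorem}

\begin{theorem}[Thurston \cite{Thurston82}, see also \cite{Kapovich}]\label{thm:thurston}
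Let $M$ be a compact connected orientable irreducible 3-manifold without incompressible tori.
\begin{itemize}
\item[(a)] If $M$ is closed, contains an incompressible surface of positive genus and is not a Seifert manifold, then $M$ is hyperbolic.
\item[(b)] If $\partial M$ is nonempty, incompressible and made of surfaces of genus at least two, and every incompressible annulus is boundary parallel, then $M$ admits a hyperbolic metric with totally geodesic boundary.
\end{itemize}
\end{theorem}

\section{Hyperbolic families of flags and their characterization}\label{sec:char}

Here we check the hypotheses of Theorem \ref{thm:thurston}(b) for $P$. In \S\ref{sec:lewy} and \S\ref{sec:tori} we show that the only possible obstruction is an annulus joining two different boundary components. Such annuli are treated in \S\ref{sec:annuli}.

\subsection{The fibration by Lewy curves}\label{sec:lewy}
For a flag $(p,\ell)\notin B_+$ one has $(x_2,x_3)\neq0$ and $(y_1,y_2)\neq0$. After rescaling, write
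\[
(x_2,x_3)=(\cos\varphi,\sin\varphi),\qquad (y_2,y_1)=(\cos\psi,\sin\psi).
\]
The angles $\varphi$ and $\psi$ are defined modulo $\pi$. They describe the line $\hat\ell$ joining $p$ to $e_1$ and the point $\hat p$ where $\ell$ meets $e_3^*$. The incidence relation becomes
\[
x_1\sin\psi+y_3\sin\varphi+\cos\varphi\cos\psi=0.
\]
This has no solution when $\varphi=\psi=0$, and otherwise it defines an affine line in the $(x_1,y_3)$-plane. Hence
\begin{equation}\label{eq:fibration}
(\varphi,\psi)\colon\FF\setminus B_+\longrightarrow(\RR/\pi\ZZ)^2\setminus\{(0,0)\}
\end{equation}
is a bundle with fiber $\RR$. It is trivial, because its base and its total space are orientable. When $\varphi\neq0$ and $\psi\neq0$, the fiber is the Lewy curve $\gamma_{\hat p\hat\ell}$ with the point $f_+$ removed.

\begin{proposition}\label{prop:free}
For each $i$, every finitely generated subgroup of the kernel of $\pi_1(\FF^\circ)\to\pi_1(\FF\setminus B_i)$ is free.
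\end{proposition}

\begin{proof}
Assume $f_i=f_+$ and let $j\neq i$. On $\alpha_{p_j}$ the angle $\varphi$ is constant and $\psi$ is a diffeomorphism onto $\RR/\pi\ZZ$. On $\beta_{\ell_j}$ the roles of the angles are exchanged. Therefore $h=\varphi+\psi$ maps each of these $2(k-1)$ circles diffeomorphically onto $\RR/\pi\ZZ$.

Let $Y\to\FF^\circ$ be the infinite cyclic cover on which $h$ is real valued. Since $h$ is defined on $\FF\setminus B_i$, the kernel in question lies in $\pi_1(Y)$. Let $A=(\RR/\pi\ZZ)\times\RR$ be the annulus whose coordinates are $\varphi$ and the fiber coordinate of \eqref{eq:fibration}. Using $h$ as the first coordinate, $Y$ is obtained from $\RR\times A$ by removing
\begin{itemize}
\item the lines $\{h\in\pi\ZZ,\ \varphi=0\}$, and
\item the graphs of $2(k-1)$ smooth maps $\RR\to A$.
\end{itemize}
Two of these graphs meet only at lifts of the flags $f_j$.

Call $c\in\RR$ exceptional if $c\in\pi\ZZ$ or if two graphs meet over $c$. The exceptional values form a discrete set. Each level $S_c=h^{-1}(c)\subset Y$ is a connected open subset of $A$, and we view $A$ as a sphere with two punctures. If $c<c'$ are consecutive exceptional values and $c<s<c'$, then by isotopy extension the interior of the slab $h^{-1}[c,c']$ is a product $(c,c')\times S_s$. So the fundamental group of the slab is the free group $\pi_1(S_s)$.

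We claim that $\pi_1(S_c)$ embeds in this group as a free factor. The complement of $S_c$ in the sphere consists of finitely many points and at most one arc, which joins the two punctures of $A$. Remove small disjoint open discs about its components. What remains is a compact surface $K$ that is a deformation retract of $S_c$. For $s$ close to $c$ one has $[c,s]\times K\subset Y$, and each of the removed discs contains at least one puncture of $S_s$. Thus $S_s$ is obtained by attaching punctured discs to $K$. The boundary of a disc with at least one puncture belongs to a free basis of its fundamental group, and the claim follows.

By van Kampen's theorem, attaching the slab $h^{-1}[c,c']$ along $S_c$ changes the fundamental group by a free product with a free group. So every finite union of consecutive slabs has free fundamental group, which injects into $\pi_1(Y)$ because the claim holds equally at the upper end of each slab. A finitely generated subgroup of $\pi_1(Y)$ lies in one of these free groups.
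\end{proof}

\begin{remark}
A related idea appears in the work of Walsh \cite{Walsh}, where the complement of a link of great circles in $S^3$ is fibered by the hemispheres bounded by one component. In our setting the circles meet, so $h$ is not a fibration. The free factor argument replaces this property.
\end{remark}

\subsection{Spheres, discs and tori}\label{sec:tori}

\begin{proposition}\label{prop:tori}
The manifold $P$ is irreducible, has incompressible boundary and contains no incompressible torus. An incompressible annulus with both boundary circles on the same component of $\partial P$ is boundary parallel.
\end{proposition}

\begin{proof}
A sphere in $P$ bounds a ball in $\FF=S^3/Q_8$. By Corollary \ref{cor:basic} this ball contains no tube, so it lies in $P$. The surface $\partial H_i$ is $\pi_1$-injective in the product $P_{ij}\supset P$, and hence in $P$.

Consider an incompressible annulus in $P$ with boundary on $\partial H_i$. Its boundary circles are essential in $\partial H_i$, so it is also incompressible in $P_{ij}$. By Theorem \ref{thm:waldhausen} it is parallel to an annulus in $\partial H_i$ across a solid torus in $P_{ij}$. This solid torus contains no tube, so it lies in $P$.

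Finally, suppose that $T\subset P$ is an incompressible torus. Since $H_2(\FF;\ZZ)=0$, it separates $\FF$. If it separated $H_i$ from $H_j$, it would separate the two boundary components of $P_{ij}\cong[0,1]\times\Sigma$. It would then project onto $\Sigma$ with degree $\pm1$, which is impossible because $\Sigma$ has genus two. Hence all tubes lie on one side of $T$, and the other side is a compact manifold $E\subset P$.

The handlebody $\FF\setminus\Int H_i$ has free fundamental group, so $T$ has a compressing disc there. The disc does not lie in $E$. The union of $E$ with a thickening of the disc is therefore a compact submanifold of the handlebody bounded by a sphere, and so it is a ball. Thus $\pi_1(T)\cong\ZZ^2$ is a subgroup of $\pi_1(P)=\pi_1(\FF^\circ)$ that maps trivially to $\pi_1(\FF\setminus B_i)$. This contradicts Proposition \ref{prop:free}.
\end{proof}

\subsection{Characterization by sign conditions}\label{sec:annuli}
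Recall the signs $\ve_{ij}$ from \eqref{eq:signs}.

\begin{theorem}\label{thm:char}
Let $(p_i,\ell_i)$ be a family of $k\geq2$ pairwise opposite flags. Then $P$ admits a hyperbolic metric with totally geodesic boundary if and only if, for all $i\neq j$, the signs
\[
\sigma_\mu=\ve_{i\mu}\ve_{j\mu},\qquad \tau_\nu=\ve_{\nu i}\ve_{\nu j}\ve_{ij}\ve_{ji},\qquad \mu,\nu\notin\{i,j\},
\]
have the following properties:
\begin{itemize}
\item[(a)] $\sigma_\mu$ takes both values $\pm1$.
\item[(b)] $\tau_\nu$ takes both values $\pm1$.
\item[(c)] There are $\mu,\nu$, possibly equal, with $\sigma_\mu=\tau_\nu$ and $\ve_{\nu\mu}\neq\ve_{\nu i}\ve_{ji}\ve_{j\mu}$.
\end{itemize}
\end{theorem}

\begin{proof}
The conditions are unchanged when one of the vectors or covectors is multiplied by a nonzero number, or when $i$ and $j$ are exchanged. Given $i\neq j$, we may thus use an adapted basis in which $p_i=e_1$, $\ell_i=e_3^*$, $p_j=e_3$ and $\ell_j=e_1^*$. If $x$ and $y$ are the coordinates of $p_\mu$ and $\ell_\nu$, then
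\begin{equation}\label{eq:adapted}
\sigma_\mu=\sgn(x_1x_3),\qquad\tau_\nu=\sgn(y_1y_3),\qquad\ve_{\nu i}\ve_{ji}\ve_{j\mu}=\sgn(x_1y_1).
\end{equation}
We identify $\FF\setminus(B_i\cup B_j)$ with $\RR\times\Sigma$, so that the end $t\to+\infty$ corresponds to $B_i$. Homology is taken with coefficients in $\ZZ_2$. The inclusions of $\Sigma$ and $\partial H_i$ into $\RR\times\Sigma$ are homotopy equivalences, so they induce the same intersection form on $H_1(\RR\times\Sigma)=H_1(P_{ij})$.

\smallskip
\emph{The conditions are sufficient.} By Proposition \ref{prop:tori} and Theorem \ref{thm:thurston}(b), it is enough to exclude an incompressible annulus $R\subset P$ joining $\partial H_i$ to $\partial H_j$. By Theorem \ref{thm:waldhausen}, such an annulus has the form $[0,1]\times c$ in a suitable product structure on $P_{ij}$, with $c$ essential.

All the circles $\alpha_{p_\mu}$ and $\beta_{\ell_\nu}$ are disjoint from $R$, so their classes are orthogonal to the class of $c$. By (a), (b) and Proposition \ref{prop:model}(d), these classes include the basis $\alpha^\pm,\beta^\pm$. Hence $c$ is null-homologous, and it divides the surface into two one-holed tori. The two sides of $R$ give a splitting
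\[
H_1(P_{ij})=V'\oplus V''
\]
into orthogonal planes. Each of the four classes $\alpha^\pm,\beta^\pm$ is represented by a circle on one side of $R$, so it lies in exactly one summand. Since $\alpha^+\cdot\beta^-=1$, these two classes lie in the same summand. The classes $\alpha^-$ and $\beta^+$ then lie in the other one.

Take $\mu,\nu$ as in (c). Since $\sigma_\mu=\tau_\nu$, the circles $\alpha_{p_\mu}$ and $\beta_{\ell_\nu}$ lie on different sides of $R$. They are therefore disjoint, so $\mu\neq\nu$. By \eqref{eq:adapted} we may rescale so that $x_1y_1>0$ and $x_3y_3>0$, and then (c) says that $\ell_\nu(p_\mu)<0$. The function
\[
\ell_\nu(\delta_tp_\mu)=x_1y_1e^t+x_2y_2+x_3y_3e^{-t}
\]
is convex, is negative at $t=0$ and tends to $+\infty$. So it has exactly one positive zero, which is simple. Consequently the half-cylinder $\bigcup_{t\geq0}\delta_t\alpha_{p_\mu}$ meets $\beta_{\ell_\nu}$ transversely in exactly one point.

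On the other hand, $\alpha_{p_\mu}$ can be homotoped to $\partial H_i$ within its own side of $R$, and then pushed to infinity in the collar $H_i\setminus B_i$. This gives a second properly mapped half-cylinder with the same boundary, disjoint from $\beta_{\ell_\nu}$. The two half-cylinders form a locally finite 2-cycle in some half-product $[t_0,\infty)\times\Sigma$, and its intersection number with $\beta_{\ell_\nu}$ is $1$. But every locally finite cycle in $[t_0,\infty)\times\Sigma$ bounds the chain that it sweeps out under translation to $+\infty$. This is a contradiction.

\smallskip
\emph{The conditions are necessary.} In a compact hyperbolic manifold with totally geodesic boundary, an essential loop in one boundary component cannot be homotoped into another, since its free homotopy class contains only one closed geodesic. So if one of the conditions fails for $i,j$, it is enough to find a properly embedded open annulus in $\FF^\circ$, with essential core, that joins the ends $B_i$ and $B_j$.

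We may first move the flags continuously through pairwise opposite families. Each bouquet then moves by a path of projective transformations and the bouquets stay disjoint, so the homeomorphism type of $\FF^\circ$ is preserved. Consider the annuli
\[
\RR\times\beta^\pm=\{y_2=0,\ \pm y_1y_3>0\},\qquad\RR\times\alpha^\pm=\{x_2=0,\ \pm x_1x_3>0\}.
\]
Suppose that the coordinates of $f_\mu$ satisfy $x_2y_2\neq0$, which can be arranged by a small move. The sum of two nonzero numbers of the same sign is nonzero, so the incidence relation shows that
\begin{equation}\label{eq:avoid}
B_\mu\ \text{ is disjoint from }\ \RR\times\beta^{\sigma_\mu}\ \text{ and from }\ \RR\times\alpha^{\tau_\mu}.
\end{equation}
If (a) or (b) fails, one of these four annuli therefore lies in $\FF^\circ$, and we are done.

Suppose that (c) fails. Taking $\mu=\nu$ gives $\tau_\mu=-\sigma_\mu$ for every $\mu$. Let $I_\pm=\{\mu\ |\ \sigma_\mu=\pm1\}$, and normalize the flags with indices in $I_+\cup I_-$ so that $x_1>0$ and $y_1>0$. Then $x_3>0>y_3$ on $I_+$, and $x_3<0<y_3$ on $I_-$. The failure of (c) also gives
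\[
\ell_\nu(p_\mu)>0,\qquad\ell_\mu(p_\nu)>0\qquad\text{for }\mu\in I_+,\ \nu\in I_-.
\]
Move the flags of $I_+$, and only these, by the projective transformations
\[
x\mapsto x+\lambda x_3e_1,\qquad y\mapsto y-\lambda y_1e_3^*,\qquad\lambda\geq0.
\]
Both positive quantities above increase with $\lambda$, and the signs of $x_1,x_3,y_1,y_3$ do not change. Hence the family stays pairwise opposite. As $\lambda\to\infty$ the moving flags converge to $f_i$. So we may assume that, for some $t_0$, the bouquets of $I_+$ lie in $\{t>t_0\}$ and those of $I_-$ lie in $\{t<t_0\}$. After a further small move, \eqref{eq:avoid} holds as well.

Let $\Sigma'$ and $\Sigma''$ be thin regular neighborhoods of $\alpha^-\cup\beta^+$ and $\alpha^+\cup\beta^-$ in $\Sigma$. They are disjoint one-holed tori, and the closure of their complement is an annulus $A_0$. By \eqref{eq:avoid}, the bouquets of $I_+$ avoid $\RR\times\Sigma'$ and those of $I_-$ avoid $\RR\times\Sigma''$. Then
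\[
\big([t_0,\infty)\times\partial\Sigma'\big)\cup\big(\{t_0\}\times A_0\big)\cup\big((-\infty,t_0]\times\partial\Sigma''\big)
\]
is the required annulus.
\end{proof}

\begin{example}
Let the $p_i$ be distinct points of a conic and let $\ell_i$ be the tangent line at $p_i$. Representatives can be chosen so that $\ve_{ij}=1$ for all $i\neq j$. Condition (a) then fails for every pair. So configurations contained in the limit circle of the Fuchsian group $\mathrm{SO}(2,1)$ never satisfy the conditions of Theorem \ref{thm:char}.
\end{example}

\section{Closed hyperbolic para-CR 3-manifolds}\label{sec:closed}

We now turn to closed manifolds. The gluing is carried out in \S\ref{sec:gluing}, explicit families of flags are given in \S\ref{sec:polygon}, and the main theorem is proved in \S\ref{sec:volume}.

\subsection{Hyperbolicity of the quotient}\label{sec:gluing}

\begin{proposition}\label{prop:closed}
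If the flags satisfy conditions (a)--(c) of Theorem \ref{thm:char} for all $i\ne j$, then the closed flat para-CR manifold $\Omega/\Gamma$ of Proposition \ref{prop:schottky} is hyperbolic.
\end{proposition}

\begin{proof}
This is the standard gluing argument. Let $S\subset\Omega/\Gamma$ be the common boundary of the two copies of $P$. Since $P$ is irreducible with incompressible boundary, $\Omega/\Gamma$ is irreducible and $S$ is incompressible.

Suppose there is an incompressible torus, and isotope it to meet $S$ transversely in the least possible number of circles. By Proposition \ref{prop:tori} this number is positive. The circles are essential, so they cut the torus into incompressible annuli in copies of $P$. By Proposition \ref{prop:tori} and the proof of Theorem \ref{thm:char}, these annuli are boundary parallel. An outermost one can be pushed across $S$, which contradicts minimality.

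In a closed orientable irreducible Seifert manifold, an incompressible surface whose components have genus two can be made transverse to the fibers, and then it cuts the manifold into interval bundles \cite[Chapter VI]{Jaco}. The connected manifold $P$ has $k\geq3$ boundary components, so it is not an interval bundle. Hence Theorem \ref{thm:thurston}(a) applies.
\end{proof}

\subsection{Flags on a regular polygon}\label{sec:polygon}
Let $r_\theta$ be the rotation through the angle $\theta$ in the $(x_1,x_2)$-plane, and let
\[
f=(p,\ell),\qquad p=(1,0,1),\qquad\ell=(1,1,-1).
\]
In the affine chart $x_3=1$, the point $p$ lies on the unit circle and $\ell$ is the line joining $p$ to $r_{\pi/2}p$. The function
\begin{equation}\label{eq:chord}
\ell(r_\theta p)=\cos\theta+\sin\theta-1
\end{equation}
vanishes only at $\theta=0$ and $\theta=\pi/2$ modulo $2\pi$, and it is positive exactly for $0<\theta<\pi/2$.

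\begin{proposition}\label{prop:polygon}
Let $k\geq5$ be odd and let $r=r_{2\pi/k}$. The flags $f_i=r^if$, $i\in\ZZ_k$, are pairwise opposite and satisfy conditions (a)--(c) of Theorem \ref{thm:char} for all $i\neq j$.
\end{proposition}

\begin{proof}
Let $m=\lfloor k/4\rfloor$, so that $m\geq1$ and $k\geq4m+1$. By \eqref{eq:chord}, for $i\neq j$ one has
\[
\ve_{ij}=\begin{cases}+1&\text{if }j-i\in\{1,\dots,m\}\pmod k,\\-1&\text{otherwise.}\end{cases}
\]
In particular the flags are pairwise opposite. By symmetry it is enough to consider $i=0$ and $1\leq j\leq(k-1)/2$.

For $\mu=j+m$ one has $\ve_{0\mu}=-1$ and $\ve_{j\mu}=1$. For $\mu=k-1$ one has $\ve_{0\mu}=\ve_{j\mu}=-1$, because $k-1-j\geq2m$. This proves (a). Since $\ve_{ij}=\ve_{-j,-i}$, condition (b) for the pair $i,j$ is condition (a) for the pair $-i,-j$.

For (c) we take $\mu=\nu$. As $\ve_{\mu\mu}=0$, we only need $\sigma_\mu\tau_\mu=1$. Set $\eta_{ij}=\ve_{ij}\ve_{ji}$. This sign is $-1$ exactly when the cyclic distance between $i$ and $j$ is at most $m$, and
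\[
\sigma_\mu\tau_\mu=\eta_{0j}\,\eta_{0\mu}\,\eta_{j\mu}.
\]
The following choices make the product positive.
\[
\begin{array}{c|c|ccc}
&\mu&\eta_{0j}&\eta_{0\mu}&\eta_{j\mu}\\\hline
j\leq m&j+m&-&+&-\\
m<j\leq2m&m&+&-&-\\
j>2m&j+m+1&+&+&+
\end{array}
\]
In the last row we used $k-\mu\geq j-m>m$.
\end{proof}

Propositions \ref{prop:closed} and \ref{prop:polygon} already give closed hyperbolic manifolds with flat para-CR structures. The simplest of them comes from five flags on a regular pentagon.

\subsection{Volume and commensurability}\label{sec:volume}
To obtain infinitely many commensurability classes we divide by the rotation $r$ and bound the volume of the quotient. We use the projection to the base of a Seifert fibration, an idea familiar from volume estimates for link complements \cite{CR}.

The circle group $\{r_\theta\}$ acts on $\FF$. If $\theta\notin\pi\ZZ$, then $r_\theta$ fixes only the point $e_3$ and the line $e_3^*$, which are not incident. So the action defines a Seifert fibration $\varpi\colon\FF\to\FF/S^1$, and for odd $k$ the subgroup $\ZZ_k=\langle r\rangle$ acts freely.

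Let $B$ be the bouquet of $f$. Neither $p$ nor $\ell$ is fixed by $r_\pi$, so $B$ avoids the exceptional fibers and $\varpi$ is injective on each of $\alpha_p$ and $\beta_\ell$. By \eqref{eq:chord}, the circle $r_\theta\alpha_p$ meets $\beta_\ell$ only for $\theta=0$ and $\theta=\pi/2$. Thus $\varpi|_B$ identifies exactly one pair of points, and these differ by $r_{\pi/2}$. Fix a compact regular neighborhood $D$ of the graph $\varpi(B)$ that avoids the cone points, and let $U=\varpi^{-1}(D)$. These choices do not depend on $k$.

\begin{proposition}\label{prop:rescale}
For every odd $k$ there is a homeomorphism $U\to U/\ZZ_k$ that agrees with the quotient map on a neighborhood of $B$.
\end{proposition}

\begin{proof}
Trivialize the principal circle bundle, so that $U=D\times\RR/2\pi\ZZ$ and $U/\ZZ_k=D\times\RR/\frac{2\pi}k\ZZ$. We construct a family of orientation preserving homeomorphisms between the two circles, depending continuously on $d\in D$.

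A fiber meets $B$ in at most two points. If there are two, their images in the quotient are distinct, since $\pi/2\notin\frac{2\pi}k\ZZ$. Hence every point of $\varpi(B)$ has a neighborhood $V$ and an orientation preserving circle homeomorphism $\chi_V$ such that $\mathrm{id}\times\chi_V$ agrees with the quotient map near $B\cap\varpi^{-1}(V)$. Cover $\varpi(B)$ by finitely many such sets $V$, and choose a partition of unity near $\varpi(B)$ with compact supports in them.

By compactness there is a neighborhood $W$ of $B$ with the following property: for every $d$, all the $\chi_V$ with nonzero weight at $d$ agree with the quotient map on $W\cap\varpi^{-1}(d)$. Let $D'\subset D$ be a smaller regular neighborhood of $\varpi(B)$, contained in $\varpi(W)$, on which the weights sum to one.

For $d\in D'$, pick a point of $W$ over $d$. Lift the relevant $\chi_V$ to increasing maps $\RR\to\RR$ that agree at this point, and take their weighted average. The average descends to a circle homeomorphism $\chi_d$. If lifts of two orientation preserving circle homeomorphisms agree at one point, then they agree wherever the homeomorphisms themselves agree. Therefore $\chi_d$ does not depend on the chosen point, depends continuously on $d$, and agrees with the quotient map on $W$. Composing with a retraction $D\to D'$ extends the family to $D$.
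\end{proof}

\begin{theorem}\label{thm:main}
For every odd $k\geq5$ there is a subgroup $\Gamma_k\cong\ZZ_k*\ZZ_k$ of $\PGL$ acting freely and properly discontinuously on an open set $\Omega_k\subset\FF$, such that $N_k=\Omega_k/\Gamma_k$ is a closed hyperbolic 3-manifold. The induced para-CR structure on $N_k$ is flat and its contact structure is tight. The manifolds $N_k$ have bounded volume and represent infinitely many commensurability classes.
\end{theorem}

\begin{proof}
Fix $g\in\PGL$ with $gf_+=f$ and $gH\subset\Int U$. Let $H_0=g\delta_TH$, with inversion $w_0$. Here $T=T(k)>0$ is so large that the tubes $H_i=r^iH_0$ are disjoint and $H_0$ lies in the neighborhood provided by Proposition \ref{prop:rescale}. The corresponding inversions are $w_i=r^iw_0r^{-i}$. Let $\Gamma\subset\Gamma^*$ and $\Omega_k=\Omega$ be as in Proposition \ref{prop:schottky}.

The rotation $r$ preserves $P$ and permutes the $w_i$ cyclically. Hence
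\[
\langle r,w_0\rangle=\Gamma^*\rtimes\ZZ_k\cong\ZZ_k*\ZZ_2.
\]
Let $\Gamma_k=\Gamma\rtimes\ZZ_k$. This subgroup of index two is the free product of $\langle r\rangle$ and $\langle w_0rw_0\rangle$. The group $\Gamma_k/\Gamma=\ZZ_k$ acts on $\Omega_k/\Gamma$ by rotating each of the two copies of $P$, and this action is free. So $N_k=\Omega_k/\Gamma_k$ is a closed orientable flat para-CR manifold. It consists of two copies of
\[
P/\ZZ_k=(\FF/\ZZ_k)\setminus\Int H_0,
\]
glued by $w_0$ along an incompressible surface of genus two. Its finite cover $\Omega_k/\Gamma$ is hyperbolic by Propositions \ref{prop:closed} and \ref{prop:polygon}. A closed 3-manifold finitely covered by a hyperbolic one is hyperbolic \cite{GMT}, so $N_k$ is hyperbolic.

An overtwisted disc in $N_k$ would lift to $\Omega_k\subset\FF$, and from there to the standard contact sphere. The latter is tight by Bennequin's theorem \cite{Bennequin}. Hence $N_k$ is tight.

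Next we bound the volume. Let $Z$ be the union of two copies of $U\setminus\Int H_0$, glued along $\partial H_0$ by $w_0$. Its boundary consists of tori. Its homeomorphism type does not depend on $T$, because the flow $g\delta_tg^{-1}$ provides a collar between the boundaries of any two of these tubes and conjugates their inversions. Thus $Z$ does not depend on $k$.

The complement of $\Int U/\ZZ_k$ in $\FF/\ZZ_k$ is a union of Seifert manifolds. By Proposition \ref{prop:rescale}, $N_k$ is therefore obtained from $Z$ by attaching Seifert manifolds along the boundary tori. Simplicial volume is subadditive under gluing along tori and vanishes for Seifert manifolds. For a closed hyperbolic 3-manifold it equals the volume divided by the volume $v_3$ of the regular ideal tetrahedron \cite[\S\S6.2, 6.5]{Thurston79}. Hence
\[
\mathrm{vol}(N_k)\leq v_3\,\|Z,\partial Z\|\qquad\text{for all }k.
\]

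Finally we distinguish the manifolds. Since $\pi_1(H_0)$ maps onto $\pi_1(\FF)$, its image in $\pi_1(\FF/\ZZ_k)$ is a normal subgroup with quotient $\ZZ_k$. By excision,
\[
H_1\big(P/\ZZ_k,\partial(P/\ZZ_k);\ZZ\big)\cong H_1(\FF/\ZZ_k,H_0;\ZZ)\cong\ZZ_k.
\]
So the manifolds $P/\ZZ_k$ are pairwise non-homeomorphic. A closed hyperbolic 3-manifold contains only finitely many incompressible surfaces of a given genus up to isotopy \cite[Corollary 2.3]{JO}. Therefore each homeomorphism type occurs only finitely often among the $N_k$.

A commensurability class contains only finitely many hyperbolic 3-manifolds of bounded volume. In the arithmetic case this is a theorem of Borel \cite{Borel}. In the non-arithmetic case the commensurator is a lattice \cite{Margulis}, and it has only finitely many subgroups of bounded index. It follows that the $N_k$ represent infinitely many commensurability classes.
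\end{proof}

\begin{corollary}\label{cor:domination}
Every closed connected oriented 3-manifold is the target of a degree one map from a closed hyperbolic 3-manifold with a flat para-CR structure. There are flat para-CR structures on mapping tori of pseudo-Anosov diffeomorphisms of closed surfaces.
\end{corollary}

\begin{proof}
By Liu and Sun \cite{LS}, every closed oriented hyperbolic 3-manifold has a finite cover that maps with degree one onto any prescribed closed connected oriented 3-manifold. By Agol \cite{Agol}, it also has a finite cover that fibers over the circle, and the monodromy is then pseudo-Anosov. Apply these results to $N_5$ and lift its para-CR structure.
\end{proof}

\begin{remark}
By \cite{KM}, the Lewy curves of all these structures coincide with their chains and define a torsion-free path geometry. We do not claim that every closed hyperbolic 3-manifold carries a flat para-CR structure, even after passing to a finite cover. Moreover, the holonomy groups above are virtually free, so the holonomy representations have infinite kernel. Our method does not decide whether there is a closed hyperbolic example with faithful holonomy.
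\end{remark}

\end{document}
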